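\documentclass[12pt,a4paper]{amsart}

\usepackage{amssymb,mathrsfs}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\FC}{\mathcal{C}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Bir}{\operatorname{Bir}}
\newcommand{\Bim}{\operatorname{Bim}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\Exc}{\operatorname{Exc}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

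\title[Burnside property]
{Burnside property for bimeromorphic groups of compact K\"ahler manifolds and of their iterated fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a finitely generated periodic group of bimeromorphic self-maps of a compact K\"ahler manifold is finite, in every dimension. The same holds for compact complex varieties, K\"ahler or not, that are iterated meromorphic fibrations with fibres in Fujiki's class $\FC$, and for all $n$-dimensional compact complex varieties of algebraic dimension at least $n-2$. The case of K\"ahler surfaces is a theorem of Cantat.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Unless it is called algebraic, a \emph{variety} is an irreducible and reduced compact complex space.

A group is \emph{periodic} if all its elements have finite order. In 1902 Burnside asked whether a finitely generated periodic group must be finite. We say that a group has the \emph{Burnside property} if this is true for its subgroups. Schur \cite{Sch11} proved that $\GL_n(\C)$ has the Burnside property, and half a century later Golod \cite{Gol64} found the first group without it. This leaves the problem of deciding which non-linear transformation groups behave like $\GL_n(\C)$.

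Much is known for regular automorphisms. Bass and Lubotzky \cite{BL83} settled the case of complex algebraic varieties. For a compact K\"ahler manifold $X$, the Burnside property of $\Aut(X)$ follows from the theorem of Fujiki and Lieberman \cite{Fuj78a}, \cite{Lie78}; see \cite{CWZ14} for the stronger Tits alternative. Jia \cite{Jia23} dealt with non-K\"ahler surfaces, apart from the hypothetical surfaces of class VII which have $b_2>0$ and contain no curve.

The group $\Bim(X)$ of bimeromorphic self-maps is harder to handle. It can be infinite-dimensional, as the Cremona groups $\Bir(\PP^n)$ are for $n\ge 2$, and in general it does not act on the cohomology of $X$. Cantat \cite{Can11} proved the Burnside property of $\Bim(X)$ for compact K\"ahler surfaces; his survey \cite{Can18} discusses how little of the two-dimensional theory is available in higher dimensions. Oguiso \cite{Ogu06} treated hyperk\"ahler manifolds. For algebraic varieties of any dimension, Cantat and Cornulier \cite{CC19} and Lonjou and Urech \cite{LU21} regularized groups with the fixed point property FW. Periodic groups, however, need not have that property \cite{Osa18}.

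We solve the problem for compact K\"ahler manifolds of all dimensions, and for a large class of non-K\"ahler ones. \emph{Fujiki's class $\FC$} consists of the varieties that have a K\"ahler bimeromorphic model. We call a variety $X$ a \emph{tower} if there are dominant meromorphic maps of varieties
\[
X=X_m\dashrightarrow X_{m-1}\dashrightarrow\cdots\dashrightarrow X_0=\{\mathrm{point}\}
\]
such that the fibre $F_i$ of $X_i\dashrightarrow X_{i-1}$ through a very general point is in $\FC$ for $i<m$, while $F_m$ is in $\FC$ or has dimension at most two. These maps are not required to be compatible with any group action.

\begin{theorem}\label{main}
If $X$ is a tower, then every finitely generated periodic subgroup of $\Bim(X)$ is finite.
\end{theorem}

Non-K\"ahler examples of towers include Calabi--Eckmann manifolds, complex parallelizable nilmanifolds, and twistor spaces of compact hyperk\"ahler manifolds. The next statement lists the main consequences. Here $a(X)$ is the algebraic dimension.

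\begin{corollary}\label{cor}
For a variety $X$, each of the following conditions implies the Burnside property of $\Bim(X)$.
\begin{enumerate}
\item $X$ is in $\FC$; for instance, $X$ is a compact K\"ahler manifold.
\item $a(X)\ge\dim X-2$; for instance, $X$ is any compact complex surface.
\item $\dim X=3$, and $X$ has a dominant meromorphic map to a curve or a surface.
\end{enumerate}
\end{corollary}

\par\vskip 1pc\noindent
{\bf The method, compared with earlier ones.}

The proof in \cite{Can11} uses an action on an infinite-dimensional hyperbolic space, which is special to surfaces. We use canonical fibrations to reduce to two opposite situations, in which $X$ is projective or has no non-constant meromorphic function.

We have not found the projective case in the literature for $\dim X\ge3$, so we include a proof (Theorem \ref{thm-proj}). It regularizes the group one dimension at a time, as in \cite{CC19} and \cite{LU21}. Property FW is replaced by the finiteness of the stabilizers of subvarieties. This comes from linearizing them in the normal directions, as was done for finite groups in \cite{Mun19} and \cite{MPZ22}, and from a boundedness theorem of Prokhorov and Shramov \cite{PS14}. It is then enough to know that a periodic group has at most one end.

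That argument is arithmetic and has no counterpart when $a(X)=0$. In this case we use Boucksom's Zariski decomposition of $K_X$ to bound the volumes of graphs. The negative part of $K_X$ plays the role of the divisors contracted on the quasi-minimal models of \cite{PS14}. We then differentiate along the cycle space and find that all conjugacy classes of the group are finite (Theorem \ref{thm-zero}). The pseudo-effectivity of $K_X$ is supplied by Ou's theorem \cite{Ou25}, and no minimal model is needed.

\vskip 2mm
Our argument does not reach all compact complex manifolds.

\begin{question}
Does $\Bim(X)$ have the Burnside property for every compact complex manifold $X$?
\end{question}

\section{Preliminaries}

\begin{notation}
Let $f:X\dashrightarrow Y$ be a dominant meromorphic map of varieties.
\begin{enumerate}
\item A \emph{very general} point is a point outside a suitable countable union of proper closed analytic subsets.
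\item If $f$ is a holomorphic submersion of manifolds near $x$, the \emph{fibre through $x$} is the irreducible component through $x$ of the closure of $f^{-1}(f(x))$.
\item $f$ is a \emph{fibration} if its general fibres are irreducible.
\item $f$ is \emph{equivariant} if there is a homomorphism $g\mapsto g_Y$ from $\Bim(X)$ to $\Bim(Y)$ with $f\circ g=g_Y\circ f$.
\end{enumerate}
\end{notation}

Let $\Gamma$ be finitely generated and periodic, and let $\Gamma\to G$ be a homomorphism to a group with the Burnside property. Its kernel has finite index, and so is again finitely generated and periodic. In proving that $\Gamma$ is finite we may therefore replace it by this kernel. We refer to this as \emph{shrinking} $\Gamma$. It is used mostly through part (1) below.

\begin{theorem}\label{thm-groups}
\begin{enumerate}
\item \textup{(Schur \cite{Sch11})} For a field $k$ of characteristic zero, $\GL_n(k)$ has the Burnside property.
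\item \textup{(\cite[Theorem 1.4]{PS14}, \cite{Bir21})} Let $k$ be a finitely generated field of characteristic zero and $X$ an algebraic variety over $k$. The finite groups of $k$-birational self-maps of $X$ have bounded order.
\end{enumerate}
\end{theorem}

The next lemma is a form, for local rings, of the linearization on the normal bundle in \cite[Lemma 2.3]{MPZ22}; see also \cite{Mun19}.

\begin{lemma}\label{lem-normal}
Let $(R,\mm)$ be a Noetherian local $\C$-algebra with residue field $\kappa$. If $\Aut(\kappa/\C)$ has the Burnside property, then so has $\Aut_{\C}(R)$.
\end{lemma}

\begin{proof}
Let $\Gamma\le\Aut_\C(R)$ be finitely generated and periodic. After shrinking, it acts trivially on $\kappa$. It then acts $\kappa$-linearly on the finite-dimensional space $\mm/\mm^2$, and after shrinking again this action is trivial too. For $g\in\Gamma$, the operator $g-\id$ is now nilpotent on each $R/\mm^j$. A unipotent operator of finite order in characteristic zero is trivial. Since $\bigcap_j\mm^j=0$, we get $g=\id$.
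\end{proof}

\begin{lemma}\label{lem-ends}
Let a finitely generated periodic group $\Gamma$ act with finite stabilizers on a set $\Omega$. Let $A\subseteq\Omega$ be such that the symmetric difference $A\triangle gA$ is finite for every $g\in\Gamma$. Then there is a $\Gamma$-invariant set $I\subseteq\bigcup_{g\in\Gamma}gA$ with $A\triangle I$ finite.
\end{lemma}

\begin{proof}
A finitely generated group with more than one end splits over a finite subgroup \cite{Sta71}, and hence contains an element of infinite order. So $\Gamma$ has at most one end. This means that a subset $B\subseteq\Gamma$ with all $B\triangle gB$ finite is finite or cofinite.

For $z\in\Omega$ the orbit map $\Gamma\to\Gamma z$ has finite fibres. Taking for $B$ the preimage of $A$, we see that $A\cap\Gamma z$ is finite or cofinite in $\Gamma z$. Let $S$ be a finite generating set. Only finitely many orbits meet $\bigcup_{s\in S}(A\triangle sA)$, and every other orbit is contained in $A$ or disjoint from $A$. We take for $I$ the union of the orbits $O$ such that $A\cap O$ is non-empty and cofinite in $O$.
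\end{proof}

We now turn to fibrations.

\begin{lemma}\label{lem-fib}
Let $f:X\dashrightarrow Y$ be an equivariant fibration. Suppose that $\Bim(Y)$ has the Burnside property, and that so has $\Bim(F)$ for the fibre $F$ through a very general point. Then $\Bim(X)$ has the Burnside property.
\end{lemma}

\begin{proof}
Let $\Gamma\le\Bim(X)$ be finitely generated and periodic. After shrinking, it acts trivially on $Y$. As $\Gamma$ is countable, at a very general point $x$ every element of $\Gamma$ is a local biholomorphism, and only the identity fixes $x$. Restriction to the fibre $F$ through $x$ thus embeds $\Gamma$ in $\Bim(F)$.
\end{proof}

The class $\FC$ is stable under subvarieties, products, meromorphic images and finite covers \cite{Fuj78b}. This yields Fujiki's $\FC$-reduction, whose construction we recall.

\begin{lemma}\label{lem-red}
If a variety $X$ dominates a positive-dimensional variety in $\FC$, then there is an equivariant fibration $f:X\dashrightarrow Y$ with $Y\in\FC$ and $\dim Y>0$.
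\end{lemma}

\begin{proof}
Choose a dominant map $f:X\dashrightarrow Y$ with $Y\in\FC$ of maximal dimension. By resolution and Stein factorization we may assume that $f$ is a fibration. For $g\in\Bim(X)$, the image of $(f,f\circ g)$ in $Y\times Y$ is in $\FC$, so it has dimension $\dim Y$. Hence $f\circ g$ is constant on the general fibre of $f$, and this image is the graph of a meromorphic map $g_Y$. The assignment $g\mapsto g_Y$ respects composition.
\end{proof}

\begin{lemma}\label{lem-tower}
Let $X$ be a tower and $f:X\dashrightarrow Y$ any dominant meromorphic map. Then the fibre $F$ of $f$ through a very general point is a tower.
\end{lemma}

\begin{proof}
Let $Z_i$ be the image of $F$ in $X_i$. Since $Z_i$ contains a very general point of $X_i$, a very general point $z$ of $Z_i$ is very general in $X_i$. The fibre of $Z_i\dashrightarrow Z_{i-1}$ through $z$ is a subvariety of the fibre of $X_i\dashrightarrow X_{i-1}$ through $z$. Both being in $\FC$ and having dimension at most two pass to subvarieties.
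\end{proof}

Finally we need some K\"ahler geometry.

\begin{theorem}\label{thm-kahler}
Let $X$ be a compact K\"ahler manifold of positive dimension.
\begin{enumerate}
\item \textup{(Campana \cite{Cam81}, \cite{Cam92})} The rational quotient $X\dashrightarrow Y$ is an equivariant fibration whose general fibres are Moishezon. If $X$ is uniruled, then $\dim Y<\dim X$.
\item \textup{(Ou \cite{Ou25})} If $X$ is not uniruled, then $K_X$ is pseudo-effective.
\item \textup{(\cite{Fuj78b}, \cite{Lie78})} The effective cycles on $X$ of a given dimension, and of volume at most a given constant, form a compact complex space, which is open and closed in the Barlet space.
\end{enumerate}
\end{theorem}

Let $D$ be a prime divisor on a compact K\"ahler manifold $X$. For a big class $\alpha\in H^{1,1}(X,\R)$, let $\nu(\alpha,D)$ be the least generic Lelong number along $D$ of a closed positive current in $\alpha$. For a pseudo-effective class put $\nu(\alpha,D):=\lim_{\varepsilon\downarrow0}\nu(\alpha+\varepsilon\beta,D)$, which does not depend on the big class $\beta$. The \emph{negative part} of $\alpha$ is $N(\alpha):=\sum_D\nu(\alpha,D)D$. The class $\alpha$ is \emph{modified nef} if $N(\alpha)=0$.

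\begin{theorem}[{Boucksom \cite[\S\S2--3]{Bou04}}]\label{thm-bou}
\begin{enumerate}
\item $N(\alpha)$ has finitely many components, and $N(\alpha+\beta)\le N(\alpha)+N(\beta)$ for pseudo-effective $\alpha$ and $\beta$.
\item If $E$ is an effective $\R$-divisor supported in $\Supp N(\alpha)$, then $N([E])=E$.
\item The modified nef classes form a closed convex cone. It contains $p_*\beta$ for every modification $p:W\to X$ with $W$ a K\"ahler manifold and every nef class $\beta$ on $W$.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{lem-neg}
Let $p:W\to X$ be a modification of compact K\"ahler manifolds, with $K_X$ pseudo-effective. Then
\[
\Supp N(K_W)=\Exc(p)\cup p^{-1}(\Supp N(K_X)).
\]
\end{lemma}

\begin{proof}
Write $K_W=p^*K_X+E$, where $E$ is effective with support $\Exc(p)$. Let $\omega$ be a K\"ahler class on $X$, let $\varepsilon>0$, and let $S$ be a closed positive current in $K_W+\varepsilon p^*\omega$. The current $S-p^*p_*S-E$ is closed, of order zero, and supported on $\Exc(p)$. So it is a real combination of exceptional divisors. Its class is zero and the classes of these divisors are linearly independent, so it vanishes.

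The closed positive currents in $K_W+\varepsilon p^*\omega$ are therefore exactly the currents $p^*T+E$, with $T$ closed and positive in $K_X+\varepsilon\omega$. Let $\varepsilon\to0$. For an exceptional prime divisor $D$ we get $\nu(K_W,D)\ge\operatorname{mult}_DE>0$. For any other we get $\nu(K_W,D)=\nu(K_X,p(D))$.
\end{proof}

\section{Proof of Theorem \ref{main}, and a further question}

We treat the two extreme values of the algebraic dimension first, then the class $\FC$ and surfaces, and towers last.

\begin{theorem}\label{thm-proj}
For every finitely generated field extension $K/\C$, the group $\Aut(K/\C)$ has the Burnside property. Equivalently, $\Bim(X)$ has the Burnside property for every Moishezon variety $X$.
\end{theorem}

\begin{proof}
We use induction on the transcendence degree $n$ of $K$, the case $n=0$ being trivial. Let $\Gamma\le\Aut(K/\C)$ be finitely generated and periodic.

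Let $\mathscr L$ be the set of subrings of $K$ of the form $A_{\mathfrak p}$, where $A$ is a finitely generated $\C$-algebra with fraction field $K$ and $\mathfrak p\in\Spec A$. Two affine models with a common local ring have a common open neighbourhood of the corresponding point. So the schemes $\Spec A$ glue, and make $\mathscr L$ an integral scheme, locally of finite type over $\C$ and in general not separated (cf.~\cite{CC19}). The group $\Gamma$ acts on $\mathscr L$ by automorphisms. The \emph{dimension} of a point is the transcendence degree of its residue field. For $Y\subseteq\mathscr L$ we write $Y_d$ for the set of points of $Y$ of dimension $d$.

\vskip 1pc\noindent
\textbf{Step 1: points of dimension $d<n$ have finite stabilizers in $\Gamma$.}

Let $H$ be such a stabilizer. It acts faithfully on the local ring of the point. By induction and Lemma \ref{lem-normal}, all finitely generated subgroups of $H$ are finite. A projective model of $K$ and the generators of $\Gamma$ are defined over a finitely generated subfield of $\C$. By Theorem \ref{thm-groups}(2), the finite subgroups of $\Gamma$ have bounded order. Hence $H$ is finite.

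\vskip 1pc\noindent
\textbf{Step 2: $\Gamma$ preserves a non-empty quasi-compact open subset of $\mathscr L$.}

Suppose that $Y$ is non-empty, open and quasi-compact, and that $Y_e$ is $\Gamma$-invariant for all $e>d$. For $d=n-1$ any affine model will do. We construct another such subset for which the invariance holds for all $e\ge d$.

For $g\in\Gamma$, the set $Y\setminus gY$ is closed in the Noetherian scheme $Y$ and has no point of dimension greater than $d$. So it has finitely many points of dimension $d$. The same applies to $gY\setminus Y$, and thus $Y_d\triangle gY_d$ is finite. By Step 1 and Lemma \ref{lem-ends}, there is a $\Gamma$-invariant set $I\subseteq\bigcup_g gY_d$ with $Y_d\triangle I$ finite.

Choose a finite union $Y'$ of translates of $Y$ which contains $Y$ and $I$. Then $Y'_e=Y_e$ for $e>d$, and $Y'_d\setminus I$ is finite. Let $Y''$ be the complement in $Y'$ of the closures of the points of $Y'_d\setminus I$. These closures contain no further point of dimension at least $d$. Therefore $Y''_d=I$ and $Y''_e=Y_e$ for $e>d$. Descending to $d=0$ finishes this step.

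\vskip 1pc\noindent
\textbf{Step 3: $\Gamma$ is finite.}

This is the argument of Bass and Lubotzky \cite{BL83}. We repeat it because the invariant scheme $Y$ of Step 2 may be non-separated. There are a finitely generated subring $A\subseteq\C$ and a flat $A$-scheme $\mathscr Y$ of finite type with $\mathscr Y\otimes_A\C=Y$, such that the generators of $\Gamma$ come from $A$-automorphisms of $\mathscr Y$. The local rings of $\mathscr Y$ are subrings of $K$ permuted by $\Gamma$, and each of them generates $K$ as a field over $\C$.

Let $(R,\mm)$ be the local ring at a closed point of $\mathscr Y$. Its residue field is finite, say of characteristic $p$. Only finitely many points of $\mathscr Y$ have a residue field of that size. So a subgroup of finite index in $\Gamma$ preserves $R$ and acts trivially on the finite ring $R/\mm^2$. This subgroup acts trivially on every $\mm^j/\mm^{j+1}$, and hence through a $p$-group on every $R/\mm^j$. Since $\bigcap_j\mm^j=0$ and $\Gamma$ is periodic, the orders of its elements are powers of $p$.

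The scheme $\mathscr Y$ has closed points of two different residue characteristics. The two resulting subgroups of finite index intersect trivially.
\end{proof}

Step 1 suggests the following question, which we do not answer. The proof of Theorem \ref{thm-zero} avoids it.

\begin{question}
Let $X$ be a compact K\"ahler manifold and $\Gamma\le\Bim(X)$ a finitely generated group. Do the finite subgroups of $\Gamma$ have bounded order?
\end{question}

\begin{theorem}\label{thm-zero}
Let $X$ be a compact K\"ahler manifold with $a(X)=0$ and $K_X$ pseudo-effective. Then $\Bim(X)$ has the Burnside property.
\end{theorem}

\begin{proof}
Put $n:=\dim X$ and fix a K\"ahler class $\omega$. Let $D_1,\dots,D_r$ be the components of $N(K_X)$, and let $X^0:=X\setminus\bigcup_iD_i$. Let $\Gamma\le\Bim(X)$ be finitely generated and periodic.

\vskip 1pc\noindent
\textbf{Step 1: two linear representations.}

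For $g\in\Bim(X)$ choose a K\"ahler resolution $W$ of its graph, with projections $p,q:W\to X$ such that $g=q\circ p^{-1}$. Apply Lemma \ref{lem-neg} to both $p$ and $q$. Each of them maps $W\setminus\Supp N(K_W)$ isomorphically onto the complement in $X^0$ of an analytic subset of codimension at least two. Removing such a subset from a complex manifold does not change $H^2$. Hence $g$ induces an automorphism $g^*$ of $H^2(X^0,\R)$, and $(gh)^*=h^*g^*$.

For $\alpha\in H^2(X,\R)$ we have $g^*(\alpha|_{X^0})=(p_*q^*\alpha)|_{X^0}$. So $\Bim(X)$ acts on
\[
V:=\operatorname{Im}\bigl(H^2(X,\R)\to H^2(X^0,\R)\bigr)
=H^2(X,\R)\big/\textstyle\sum_i\R[D_i].
\]
It also acts on the space $\mathfrak g$ of meromorphic vector fields on $X$. Any $n+1$ such fields are linearly dependent over the field of meromorphic functions, which is $\C$. Thus $\dim_\C\mathfrak g\le n$. After shrinking, $\Gamma$ acts trivially on $V$ and on $\mathfrak g$.

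\vskip 1pc\noindent
\textbf{Step 2: the graphs of the elements of $\Gamma$ have bounded volume.}

For $g\in\Gamma$ we can now write
\[
p_*q^*\omega=\omega+\sum_ic_i(g)[D_i],\qquad c(g)\in\R^r .
\]
This class is modified nef by Theorem \ref{thm-bou}(3). Suppose that the vectors $c(g)$ are unbounded. Divide by $\|c(g)\|$ and pass to a limit. We obtain a non-zero $\R$-divisor $E$, supported in $\bigcup_iD_i$, whose class is modified nef. Write $E=E_+-E_-$, with $E_\pm$ effective and without common component. By Theorem \ref{thm-bou},
\[
E_+=N([E_+])\le N([E])+N([E_-])=E_-.
\]
So $E_+=0$. Then $-[E_-]$ is pseudo-effective, and intersecting with $\omega^{n-1}$ gives $E_-=0$. This contradiction shows that $c(g)$ is bounded.

Put $d_k(g):=(q^*\omega)^k\cdot(p^*\omega)^{n-k}$. Then $d_0(g)=\omega^n$, and $d_1(g)=p_*q^*\omega\cdot\omega^{n-1}$ is bounded. By the Khovanskii--Teissier inequalities the positive sequence $d_k(g)$ is log-concave in $k$, so $d_k(g)\le d_1(g)^k/d_0(g)^{k-1}$. For the product metric, the volume of the graph of $g$ is $\frac1{n!}\sum_k\binom nk d_k(g)$. It is therefore bounded.

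\vskip 1pc\noindent
\textbf{Step 3: every conjugacy class of $\Gamma$ is finite.}

Identify the elements of $\Gamma$ with their graphs. By Step 2 and Theorem \ref{thm-kahler}(3), the Zariski closure of $\Gamma$ in the Barlet space of $X\times X$ is compact. It has finitely many irreducible components. Fix one of them, $T_0$, and fix $\gamma\in\Gamma$. It is enough to show that $g^{-1}\gamma g$ is the same for all $g\in\Gamma\cap T_0$.

Let $T\to T_0$ be a resolution, and let $Z\subseteq T\times X\times X$ be the support of the induced family of cycles. It has pure dimension $\dim T+n$ and its fibres over $T$ have dimension $n$. So each of its components dominates $T$. The graphs of elements of $\Gamma$ are Zariski dense in $T$. They are irreducible, and of degree one over both factors. Hence $Z$ is irreducible and both projections $Z\to T\times X$ are bimeromorphic. In other words, $Z$ defines a bimeromorphic map
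\[
\Phi:T\times X\dashrightarrow T\times X,\qquad \Phi(t,x)=(t,\varphi_t(x)).
\]

Let $\partial$ be a coordinate vector field on a chart $B\subseteq T$, regarded as a vector field on $B\times X$. Then $\Phi_*\partial=\partial+v$, where $v$ is meromorphic and tangent to the factor $X$. For general $t\in B$, the restriction of $v$ to $\{t\}\times X$ lies in $\mathfrak g$, and so it is fixed by $\gamma$. Thus $\id\times\gamma$ preserves $\Phi_*\partial$, and $\Phi^{-1}\circ(\id\times\gamma)\circ\Phi$ preserves $\partial$. The latter map commutes with the projection to $T$, so its second component has zero derivative with respect to $t$. As $T$ is connected, there is $\gamma'\in\Bim(X)$ with
\[
\Phi^{-1}\circ(\id\times\gamma)\circ\Phi=\id\times\gamma'.
\]

It remains to specialize this identity to every $g\in\Gamma\cap T_0$. Let $U\subseteq X$ be a dense Zariski open set on which $\gamma$ and $\gamma'$ are holomorphic. The map $(t,x,y)\mapsto(t,\gamma'x,\gamma y)$ sends a dense subset of $Z\cap(T\times U\times U)$ into $Z$. By continuity it sends all of this set into $Z$. Choose $t\in T$ lying over $g$. For general $x$ the point $(t,x,gx)$ lies in $Z\cap(T\times U\times U)$, so $(\gamma'x,\gamma gx)$ lies on the graph of $g$. Hence $g^{-1}\gamma g=\gamma'$.

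\vskip 1pc\noindent
\textbf{Conclusion.}

By Step 3, each member of a finite generating set has a centralizer of finite index. So the centre of $\Gamma$ has finite index. It is a finitely generated periodic abelian group, hence finite.
\end{proof}

\begin{theorem}\label{thm-C}
If $X\in\FC$, then $\Bim(X)$ has the Burnside property.
\end{theorem}

\begin{proof}
We may assume that $X$ is a K\"ahler manifold, and we use induction on $n=\dim X$. By Theorem \ref{thm-proj} we may assume $a(X)<n$. The base and the fibres of a fibration of $X$ are in $\FC$. By Lemma \ref{lem-fib}, we may thus assume that $X$ has no equivariant fibration $X\dashrightarrow Y$ with $0<\dim Y<n$.

The algebraic reduction is an equivariant fibration, so $a(X)=0$. Since $X$ is not Moishezon, its rational quotient is not a point, and so it has dimension $n$. By Theorem \ref{thm-kahler}, $X$ is not uniruled and $K_X$ is pseudo-effective. Now Theorem \ref{thm-zero} applies.
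\end{proof}

For automorphism groups, all cases of the next theorem but the last one in its proof are covered by \cite{Jia23}.

\begin{theorem}\label{thm-surf}
If $X$ is a variety of dimension at most two, then $\Bim(X)$ has the Burnside property.
\end{theorem}

\begin{proof}
By Theorem \ref{thm-C}, and by Lemma \ref{lem-fib} applied to the algebraic reduction, we may assume that $X$ is a smooth minimal non-K\"ahler surface with $a(X)=0$. Then $X$ is of class VII, it contains finitely many curves, $c_2(X)=b_2(X)$, and $\Bim(X)=\Aut(X)$; see \cite{BHPV04} and \cite{PS21}. Let $\Gamma\le\Aut(X)$ be finitely generated and periodic.

Suppose that $X$ contains an irreducible curve. After shrinking, $\Gamma$ preserves this curve, and by Theorem \ref{thm-proj} we may assume that it acts trivially on it. Then $\Gamma$ fixes a point $x$. It acts faithfully on $\mathcal O_{X,x}$, so it is finite by Lemma \ref{lem-normal}.

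Suppose that $X$ contains no curve and $b_2(X)=0$. By Bogomolov's theorem \cite{Tel94}, $X$ is an Inoue surface. Periodic groups of automorphisms of Inoue surfaces are virtually abelian \cite{Jia23}, so $\Gamma$ is finite.

Suppose finally that $X$ contains no curve and $c_2(X)>0$. After shrinking, $\Gamma$ acts trivially on all the spaces $H^j(X,\Omega_X^i\otimes E)$, for $E=\mathcal O_X$ and for $E=\Omega^1_X$. Assume that there is an element $g\ne\id$ in $\Gamma$. Its fixed points are isolated. They are non-degenerate, because an automorphism of finite order is linearizable near a fixed point. The holomorphic Lefschetz formula \cite{AB68} and Riemann--Roch give
\[
\sum_{gx=x}\tr(g^*|E_x)=\sum_i(-1)^i\chi(X,\Omega^i_X\otimes E)=\operatorname{rank}(E)\,c_2(X).
\]
For $E=\mathcal O_X$ this says that $g$ has $c_2(X)>0$ fixed points. For $E=\Omega^1_X$ it says that the $2c_2(X)$ eigenvalues of $dg$ at these points add up to $2c_2(X)$. They are roots of unity, so they all equal $1$. This contradicts non-degeneracy.
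\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We use induction on $\dim X$. By Theorem \ref{thm-surf} we may assume $\dim X\ge3$. Let $i$ be the least index with $\dim X_i>0$. Then $X_i=F_i$, and this variety is in $\FC$, because either $i<m$ or $\dim F_m\ge3$. By Lemma \ref{lem-red} there is an equivariant fibration $X\dashrightarrow Y$ with $Y\in\FC$ and $\dim Y>0$.

The group $\Bim(Y)$ has the Burnside property by Theorem \ref{thm-C}. The fibre $F$ through a very general point has smaller dimension than $X$, and it is a tower by Lemma \ref{lem-tower}. So $\Bim(F)$ has the Burnside property by induction. Lemma \ref{lem-fib} completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Case (1) is Theorem \ref{thm-C}. In case (2), the algebraic reduction exhibits $X$ as a tower.

In case (3) we may assume $a(X)=0$, by (2). Resolution and Stein factorization then give a fibration $f:X\dashrightarrow S$ onto a smooth surface with $a(S)=0$. Let $g\in\Bim(X)$. If $f\circ g$ were not constant on the general fibre of $f$, then a curve would pass through a general point of $S$. This is impossible, since $S$ contains only finitely many curves. Hence $f$ is equivariant, and we conclude by Lemma \ref{lem-fib} and Theorem \ref{thm-surf}.
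\end{proof}

\end{document}
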